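\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
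\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Multiplicities in branching rules for $p$-adic groups]{Multiplicities in branching rules to maximal compact subgroups of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, with $p$ arbitrary, and let $\K$ be a maximal compact subgroup. We determine which irreducible representations of $G$ have bounded multiplicities upon restriction to $\K$. They are those on whose wave front set a certain subgroup of a minimal parabolic subgroup acts coisotropically. For split groups this means that the wave front set is spherical, and for unitary groups we list the partitions that occur. We also prove that every irreducible representation of a unitary or special orthogonal group of Witt index one is multiplicity free on $\K$. As applications, we classify the groups whose irreducible representations all have bounded multiplicities, and those for which the bound is uniform.
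\end{abstract}

\maketitle

\section{Introduction}

An irreducible smooth representation $\pi$ of a reductive $p$-adic group $G$ breaks up, on a maximal compact subgroup $\K$, into irreducible representations $\tau$ with finite multiplicities $m(\pi,\tau)$. The branching problem asks for these numbers. It was solved for $\mathrm{GL}(2)$ by Casselman~\cite{Cas} and, for odd $p$, for $\mathrm{SL}(2)$ by Nevins~\cite{Nev05,Nev13} and for unramified $\mathrm{U}(1,1)$ by Tiwari~\cite{Tiw}. Tiwari's decompositions are multiplicity free and are governed by nilpotent orbits, and she asks whether the patterns she finds survive for unitary groups of higher rank.

For larger groups, the multiplicities have been studied one family at a time. Examples are the Grassmann representations of $\mathrm{GL}(n)$~\cite{BO}, the Weil representation (see~\cite{Tak}), and principal series of $\mathrm{GL}(3)$~\cite{CN,OS,Dag}, where multiplicity one already fails. The expansions of~\cite{HV,Nev24} compare the restrictions of different representations near the identity, but those available in higher rank do not break them into irreducibles. A list of all constituents is not expected in general, since no classification of the irreducible representations of $\K$ is in sight.

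Our goal is to decide, for every $G$ and every $\pi$, whether the multiplicities stay bounded, and to find the groups that behave like $\mathrm{U}(1,1)$. Let $F$ be a finite extension of $\mathbb{Q}_p$ and $G=\mathbf{G}(F)$, with $\mathbf{G}$ connected and reductive. Choose a minimal parabolic $F$-subgroup $\mathbf{P}_0=\mathbf{M}\mathbf{N}_0$, let $\mathbf{M}^1$ be the largest connected anisotropic subgroup of $\mathbf{M}$, and put
\[
\mathbf{R}=\mathbf{M}^1\mathbf{N}_0 .
\]
Let $\WF(\pi)$ be the Zariski closure of the union of the nilpotent orbits occurring in the local character expansion of $\pi$. An action on a symplectic variety is \emph{coisotropic} if its generic orbits are coisotropic.

\begin{maintheorem}[Theorem~\ref{main}]\label{A}
For a smooth complex representation $\pi$ of $G$ of finite length, the following are equivalent:
\begin{enumerate}
\item the multiplicities $m(\pi,\tau)$ are bounded as $\tau$ runs over the irreducible representations of $\K$;
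\item $\mathbf{R}$ acts coisotropically on every nilpotent orbit occurring in the local character expansion of $\pi$;
\item the Poisson algebra $F[\WF(\pi)]^{\mathbf{R}}$ is commutative.
\end{enumerate}
\end{maintheorem}

Thus boundedness depends only on the geometric wave front set. Our first application makes the criterion explicit.

\begin{maintheorem}[Corollaries~\ref{split} and~\ref{unitary}]\label{B}
If $\mathbf{G}$ is split, then $\pi$ has bounded multiplicities if and only if $(\ad X)^4=0$ for all $X\in\WF(\pi)$, that is, if and only if $\WF(\pi)$ consists of spherical orbits.

If $G$ is a unitary group of Witt index at least two, then $\pi$ has bounded multiplicities if and only if $\rk(X^2)\le 1$ for all $X\in\WF(\pi)$. The one exception is the non-quasi-split group in six variables, where the condition is $X^3=0$.
\end{maintheorem}

The next result concerns all representations of $G$ at once. Its first part is proved independently of Theorem~\ref{A}.

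\begin{maintheorem}[Theorems~\ref{multone}, \ref{rankone} and~\ref{uniform}]\label{C}
\leavevmode
\begin{enumerate}
\item Let $G$ be $\mathrm{U}(V)$, or $\mathrm{SO}(V)$ with $\dim V\geq3$, where $V$ has Witt index one. Then every irreducible representation of $G$ is multiplicity free on every maximal compact subgroup.
\item In general, every irreducible representation of $G$ has bounded multiplicities if and only if every $F$-simple factor of $\mathbf{G}$ has $F$-rank at most one.
\item There is a bound independent of the representation if and only if every isotropic simple ideal of $\fg$ is $\mathfrak{su}(V)$ or $\mathfrak{so}(V)$, for a space $V$ of Witt index one over a finite extension of $F$.
\end{enumerate}
\end{maintheorem}

This settles the question of~\cite{Tiw} as far as multiplicities are concerned. Multiplicity one holds for $\mathrm{U}(1,1)$, $\mathrm{U}(2,1)$ and $\mathrm{U}(3,1)$, ramified or not, and also for $p=2$. On the other hand, every generic representation of a quasi-split unitary group in at least four variables has unbounded multiplicities.

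The closest earlier results are archimedean. Koornwinder~\cite{Koo} gave a proof by Gelfand's method that the real groups $\mathrm{SO}_0(n,1)$ and $\mathrm{SU}(n,1)$ have multiplicity one. The link between multiplicities and coisotropic actions goes back to Guillemin and Sternberg~\cite{GS}, and it was developed for $(\fg,\mathfrak{k})$-modules by King~\cite{Kin}, Petukhov~\cite{Pet} and Kitagawa~\cite{Kit}. In those results the acting group is the complexification of the subgroup to which one restricts. Here $\K$ is open, hence Zariski dense, and that role is taken over by the non-reductive group $\mathbf{R}$.

Our main tool is a reduction along the highest root. Howe's orbit method and the local character expansion express multiplicities as volumes in nilpotent orbits. We prove that boundedness of these volumes is unchanged on passing to the slice through a root vector, which is a Hamiltonian space for a smaller group. The construction is modelled on degenerate Whittaker models~\cite{MW}, and iterating it follows Kostant's cascade of orthogonal roots. It ends with a compact group, where the volumes can be estimated directly.

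The plan of the article is the following. Background is collected in \S\ref{background}, and \S\ref{kirillov} converts multiplicities into volumes. The reduction occupies \S\ref{reduction}, and Theorem~\ref{A} is proved in \S\ref{criterion}. Multiplicity one is the subject of \S\ref{wittone}, and \S\ref{applications} contains the applications.

\section{Notation and background}\label{background}

\subsection{The field}
We fix a uniformizer $\varpi$ of $F$ and a nontrivial additive character $\psi$. The absolute value is normalized by $|\varpi|=q^{-1}$, where $q$ is the order of the residue field. Vector spaces over $F$ carry fixed norms. We write $f\ll g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$.

\subsection{Some structure theory}
Algebraic groups over $F$ are set in boldface, their groups of $F$-points in italics, and their Lie algebras in gothic letters. Reductive groups are connected. For a reductive group $\mathbf{H}$ we identify $\fh^*$ with $\fh$ by the trace form $\langle\,,\rangle$ of a faithful representation. This form is nondegenerate on the Lie algebra of every reductive subgroup.

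We use the notation $\mathbf{P}_0=\mathbf{M}\mathbf{N}_0$ and $\mathbf{R}=\mathbf{R}_H=\mathbf{M}^1\mathbf{N}_0$ for $\mathbf{H}$ as well. Here $\mathbf{M}$ is the centralizer of a maximal split torus $\mathbf{A}$, and $\fm^1=\fm\cap\mathfrak{a}^\perp$. The group $\mathbf{R}$ is normal in $\mathbf{P}_0$.

\begin{lemma}\label{separate}
Let $\mathbf{X}$ be an irreducible affine $\mathbf{H}$-variety whose $F$-points are Zariski dense. At a generic point of $\mathbf{X}$, the differentials of the functions in $F[\mathbf{X}]^{\mathbf{R}}$ cut out the tangent space of the $\mathbf{R}$-orbit.
\end{lemma}

\begin{proof}
Suppose first that $\mathbf{H}$ is anisotropic, so that $\mathbf{R}=\mathbf{H}$. An $F$-point with non-closed orbit is moved towards the boundary of that orbit by a nontrivial cocharacter defined over $F$~\cite{Kem}. There are no such cocharacters, so all $F$-points have closed orbits. Hence some orbit of maximal dimension is closed, and there is an invariant function that is nonzero on it and vanishes on all orbits of smaller dimension. Where this function is nonzero, all orbits are closed and so are separated by invariants.

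In general, $F[\mathbf{X}]^{\mathbf{N}_0}$ is finitely generated~\cite{Gro}. Its field of fractions is $F(\mathbf{X})^{\mathbf{N}_0}$, as $\mathbf{N}_0$ is unipotent, so it separates generic $\mathbf{N}_0$-orbits. Apply the first case to the action of $\mathbf{M}^1$ on its spectrum.
\end{proof}

\subsection{Hamiltonian cones}
For $X\in\fh$ put $B_X(Y,Y')=\langle X,[Y,Y']\rangle$.

\begin{definition}
A \emph{Hamiltonian cone} for $\mathbf{H}$ consists of
\begin{itemize}
\item a connected smooth $F$-variety $\bW$ with a symplectic form $\omega$, and a Hamiltonian action of $\mathbf{H}$ with equivariant moment map $\Phi\colon\bW\to\fh$;
\item a commuting action of $\mathbf{G}_m$, in which $s$ multiplies $\omega$ and $\Phi$ by $s^2$;
\item a nonempty open subset $W\subseteq\bW(F)$ stable under $H\times F^\times$.
\end{itemize}
We write $\vol$ for the Liouville measure on $W$, and $\nu_W$ for its image under $\Phi$. The latter is an $H$-invariant measure on $\fh$ with values in $[0,\infty]$.
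\end{definition}

The set $W$ is Zariski dense in $\bW$, and proper subvarieties have volume zero. The main example is a nilpotent $H$-orbit $\cO\subset\fh$ inside its $\mathbf{H}$-orbit $\mathbf{O}$. In this case $\nu_\cO$ is the orbital measure, which is locally finite~\cite{Rao}. Cotangent bundles of homogeneous spaces are further examples.

Write $\fh_w$ for the stabilizer of $w$, and $U^\omega$ for the symplectic orthogonal of a subspace $U\subseteq T_w\bW$. Then
\begin{equation}\label{moment}
\ker d\Phi_w=(\fh w)^\omega,\qquad \operatorname{im}d\Phi_w=\fh_w^\perp,\qquad \omega(Yw,Y'w)=B_{\Phi(w)}(Y,Y'),\qquad \Phi(w)\in\fh_w^\perp .
\end{equation}
The first three identities are standard. The fourth follows from the second by differentiating the action of $\mathbf{G}_m$.

For a subgroup $\mathbf{S}\subseteq\mathbf{H}$, let $\kappa_S(\bW)$ be the rank of $\omega$ on $(\fs w)^\omega$ at a generic point $w$. Thus $\mathbf{S}$ acts coisotropically exactly when $\kappa_S(\bW)=0$. Let $a$ be the dimension of $\Phi(\bW)$, and $b$ the dimension of a generic orbit in it. By~\eqref{moment}, the space $(\fh w)^\omega$ has dimension $\dim\bW-a$ and its radical has dimension $a-b$. Hence
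\begin{equation}\label{defect}
\kappa_H(\bW)=\dim\bW-2a+b .
\end{equation}

\begin{lemma}\label{closure}
Let $\mathbf{O}$ and $\mathbf{O}'\subseteq\overline{\mathbf{O}}$ be nilpotent orbits with $F$-points. Then $\kappa_R(\mathbf{O})=0$ if and only if $F[\overline{\mathbf{O}}]^{\mathbf{R}}$ is Poisson commutative, and in that case $\kappa_R(\mathbf{O}')=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{separate}, the Hamiltonian vector fields of the invariants span $(\fr w)^\omega$ at a generic point. This gives the first claim. Restriction $F[\overline{\mathbf{O}}]\to F[\overline{\mathbf{O}'}]$ is a Poisson homomorphism with an $\mathbf{H}$-equivariant linear section, so it is surjective on $\mathbf{R}$-invariants. This gives the second.
\end{proof}

\subsection{Representation theory}\label{reptheory}
Representations are smooth and complex. Let $\K'\subseteq\K$ be compact open subgroups of $G$, and let $\tau'$ be an irreducible representation of $\K'$ contained in $\tau$. Then $m(\pi,\tau)\le m(\pi,\tau')$, and $\Ind_{\K'}^{\K}\tau'$ has length at most $[\K:\K']$. By Frobenius reciprocity,
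\[
\sup_\tau m(\pi,\tau)\le\sup_{\tau'}m(\pi,\tau')\le[\K:\K']\,\sup_\tau m(\pi,\tau).
\]
So the property of having \emph{bounded multiplicities} does not depend on the compact open subgroup.

If $\pi$ has finite length, the local character expansion~\cite[Theorem~16.2]{HC} provides a linear combination
\[
\nu_\pi=\sum_{\cO}c_\cO(\pi)\,\nu_\cO
\]
over the finitely many nilpotent $G$-orbits, such that $\operatorname{tr}\pi(f)=\nu_\pi(\widehat{f\circ\exp})$ for all $f$ supported near $1$. We say that $\cO$ \emph{occurs} in the expansion if $c_\cO(\pi)\neq0$.

\section{Irreducible representations of small compact subgroups}\label{kirillov}

Let $\fs\subseteq\fh$ be the Lie algebra of an algebraic subgroup, with a fixed basis. For $X\in\fh$ put
\[
d_\fs(X)=\max_I|\Pf_I(B_X)|,
\]
where $I$ runs over the subsets of the basis of even size, $\Pf_I$ is the Pfaffian on the span of $I$, and $\Pf_\emptyset=1$. We abbreviate $d=d_\fh$. If $\lambda_1,\lambda_1,\lambda_2,\lambda_2,\dots$ are the elementary divisors of $B_X$ on $\fs$, then $d_\fs(X)=\prod_i\max(1,|\lambda_i|)$. Hence $d_\fs(X)$ changes by at most a bounded factor if we change the basis, add a bounded element to $X$, multiply $X$ by a fixed scalar, or conjugate $X$ by an element of a fixed compact subset of $S$.

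Let $\cL\subset\fs$ be a sufficiently small multiple of a given lattice. Then $K=\exp\cL$ is a group, and $K_*=\exp(2\cL)$ is a normal subgroup, equal to $K$ if $p$ is odd. The exponential map preserves Haar measure. Let $\Lambda\subset\fs^*$ be the annihilator of $2\cL$ with respect to $\psi$. We use Howe's orbit method in the following form, which includes $p=2$; see~\cite{How}, \cite[\S17]{HC} and~\cite{BS}.

\begin{theorem}\label{howe}
There is a bijection $\Omega\mapsto[\Omega]$ from the $K$-orbits in $\fs^*/\Lambda$ to the $K$-orbits of irreducible representations of $K_*$, such that
\[
\sum_{\tau\in[\Omega]}\deg(\tau)\,\chi_\tau(\exp Y)=\sum_{X\in\Omega}\psi(X(Y))\qquad(Y\in2\cL).
\]
\end{theorem}

For $Y\in\cL$, the operator $(e^{\ad Y}-1)/\ad Y$ is an automorphism of $\Lambda$. So the stabilizer of $X+\Lambda$ in $K$ is $\exp\{Y\in\cL\mid Y\cdot X\in\Lambda\}$, whose index is $\asymp d_\fs(X)^2$. Setting $Y=0$ in the theorem gives $|\Omega|=\#[\Omega]\cdot\deg(\tau)^2$, and $\#[\Omega]\le[K:K_*]$. Therefore
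\begin{equation}\label{degree}
|\Omega|\asymp d_\fs(X)^2,\qquad\deg(\tau)\asymp d_\fs(X)\qquad(X\in\Omega,\ \tau\in[\Omega]).
\end{equation}

From now on $\cL$, $K$ and $\Lambda$ refer to $\fs=\fh$. For a subgroup $\mathbf{S}$ we put $K_S=\exp(\cL\cap\fs)$, which equals $K\cap S$ once $\cL$ is small.

\begin{definition}
A positive or complex measure $\nu$ on $\fh$ is \emph{moderate} if $d(X)\,|\nu(X+\Lambda)|$ is bounded for $X\in\fh$. A Hamiltonian cone is moderate if $\nu_W$ is.
\end{definition}

The condition passes to larger lattices, and for positive measures it does not depend on the lattice. If $\nu$ is positive and invariant, then~\eqref{degree} shows that it is equivalent to
\begin{equation}\label{second}
\nu\bigl(J(X+\Lambda')\bigr)\ll d(X),
\end{equation}
for any given compact open subgroup $J\subseteq H$ and lattice $\Lambda'$.

\begin{lemma}\label{formula}
Let $\pi$ be a representation of $G$ of finite length, and let $\cL$ be small enough. If $X\in\Omega$ and $\tau\in[\Omega]$, then $m(\pi,\tau)=\deg(\tau)\,\nu_\pi(X+\Lambda)$. In particular, $\pi$ has bounded multiplicities if and only if $\nu_\pi$ is moderate.
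\end{lemma}

\begin{proof}
All $\tau\in[\Omega]$ have the same degree and the same multiplicity. By Theorem~\ref{howe}, the Fourier transform of the sum of their central idempotents is the characteristic function of $\Omega+\Lambda$. The local character expansion gives $\#[\Omega]\deg(\tau)\,m(\pi,\tau)=|\Omega|\,\nu_\pi(X+\Lambda)$. Now use $|\Omega|=\#[\Omega]\deg(\tau)^2$ and~\eqref{degree}.
\end{proof}

The upper bound in \S\ref{reduction} rests on the next inequality. Its content is that a nonzero multiplicity is at least one.

\begin{lemma}\label{integrality}
Let $\mathbf{P}\subseteq\mathbf{H}$ be a parabolic subgroup with unipotent radical $\mathbf{N}$, let $\nu$ be a positive invariant measure on $\fh$, and let $\Lambda'\supseteq\Lambda$ be a lattice. Then
\[
d(X)\,d_\fp(X)\,\nu(X+\Lambda')\ll\nu\bigl(K_P(X+\Lambda'+\fn)\bigr).
\]
\end{lemma}

\begin{proof}
Splitting $X+\Lambda'$ into cosets of $\Lambda$, we may assume $\Lambda'=\Lambda$. Let $\Omega$ be the $K$-orbit of $X$ in $\fh/\Lambda$. Let $\Omega_P$ be its $K_P$-orbit in $\fh/(\Lambda+\fn)$, the dual group of $2\cL\cap\fp$. Take the inner product, over $\exp(2\cL\cap\fp)$, of the two corresponding formulas of Theorem~\ref{howe}. We find that the number of elements of $\Omega$ lying over $\Omega_P$ is
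\[
\sum_{\tau\in[\Omega]}\ \sum_{\sigma\in[\Omega_P]}\deg(\tau)\deg(\sigma)\,m(\tau,\sigma).
\]
This number is not zero, so it is $\gg d(X)d_\fp(X)$ by~\eqref{degree}. The elements counted are disjoint cosets of $\Lambda$ inside $K_P(X+\Lambda+\fn)$, and each has measure $\nu(X+\Lambda)$.
\end{proof}

\begin{lemma}\label{cotangent}
Let $\mathbf{Y}$ be a homogeneous $\mathbf{H}$-variety such that $\mathbf{Y}(F)$ is compact and nonempty. If $C^\infty(\mathbf{Y}(F))$ has bounded multiplicities, then the cone $T^*\mathbf{Y}(F)$ is moderate.
\end{lemma}

\begin{proof}
Let $y\in\mathbf{Y}(F)$ have stabilizer $\mathbf{S}$, and take $\cL$ so small that $K_*\cap S=\exp(2\cL\cap\fs)$. Average Theorem~\ref{howe} over this group. The number of cosets in $\Omega$ that meet $\fs^\perp$ is then $\sum_{\tau\in[\Omega]}\deg(\tau)\dim\tau^{K_*\cap S}$. By Frobenius reciprocity and the hypothesis, this is $\ll d(X)$ for $X\in\Omega$.

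The moment map identifies $T_y^*\mathbf{Y}$ with $\fs^\perp$. So the part of $\Phi^{-1}(\Omega+\Lambda)$ lying over $Ky$ has volume $\ll d(X)$. Thus the part of the cone over $Ky$ contributes a moderate measure, and finitely many such open orbits cover $\mathbf{Y}(F)$.
\end{proof}

\section{Reduction along the highest root}\label{reduction}

In this section $W$ is a Hamiltonian cone for $\mathbf{H}$, and $\fh_1$ is an isotropic $F$-simple ideal of $\fh$. We write $\fh=\fh_1\oplus\fh'$ and $X=X^1+X'$, and we let $\mathbf{H}_1$ and $\mathbf{H}'$ be the corresponding connected subgroups. We assume that the component $\Phi^1$ of $\Phi$ is not identically zero.

\subsection{Construction of the slices}
Let $\theta$ be the highest relative root of $\fh_1$. Its coroot $\theta^\vee$ defines a grading $\fh=\bigoplus_{|i|\le2}\fh(i)$, in which $\fh(\pm2)$ are the root spaces of $\pm\theta$. Let $\mathbf{P}$ and $\mathbf{N}$ be the parabolic subgroup and its unipotent radical given by
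\[
\fn=\fh(1)\oplus\fh(2),\qquad\fp=\fh(0)\oplus\fn,\qquad\text{and put}\qquad k=\dim\fh(2)+\tfrac12\dim\fh(1).
\]
For $t=\varpi^{-2j}$ we write $\gamma_t=\theta^\vee(\varpi^j)$. This element acts by $t$ on $\fh(-2)$, and its determinant on $\fn$ has absolute value $|t|^{-k}$.

Every nonzero $e\in\fh(-2)$ belongs to an $\mathfrak{sl}_2$-triple with neutral element $h_\theta=d\theta^\vee(1)$. Let $\mathbf{Q}^+$ be the centralizer of $e$ and $h_\theta$, and let $\mathbf{Q}$ be its identity component, which is reductive. Put $\fc=[e,\fh(2)]\subseteq\fm$. By $\mathfrak{sl}_2$-theory, $\fh(0)$ is the orthogonal direct sum of $\fq$ and $\fc$, and $\ad e$ gives bijections
\begin{equation}\label{bijections}
\fh(2)\longrightarrow\fc\longrightarrow\fh(-2),\qquad\fh(1)\longrightarrow\fh(-1).
\end{equation}
Since $\fc\subseteq\fm$, all root spaces in $\fh(0)$ lie in $\fq$. The torus $(\ker\theta)^\circ\subset\mathbf{A}$ is maximal split in $\mathbf{Q}$, because $\mathbf{Q}$ commutes with $\theta^\vee$ and does not contain its image. Hence $\mathbf{P}_0\cap\mathbf{Q}$ is a minimal parabolic subgroup of $\mathbf{Q}$, and
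\begin{equation}\label{rdecomp}
\fp_0=(\fp_0\cap\fq)\oplus\fc\oplus\fn,\qquad\fr_H=\fr_Q\oplus\fc'\oplus\fn,
\end{equation}
where $\fc'$ is the hyperplane of $\fc$ orthogonal to $h_\theta$.

By~\eqref{bijections}, an element of $\fh$ whose component in $\fh(-2)$ is $e$ is carried into $e+\fq+\fn$ by a unique element of $N$. Indeed, $\fh(1)$ removes its component in $\fh(-1)$, and then $\fh(2)$ removes its component in $\fc$. We define
\[
\bW_e=\Phi^{-1}(e+\fq+\fn),\qquad W_e=W\cap\bW_e(F),
\]
and we let $\Phi_e\colon\bW_e\to\fq$ be the $\fq$-component of $\Phi$.

\begin{lemma}\label{pfaffian}
Fix $e$. Let $t\in F^\times$, $\xi\in\fq$, $y\in\fn$ and $X=te+\xi+y$.
\begin{enumerate}
\item The Pfaffian of $B_X$ on $\fc\oplus\fn$ is a nonzero constant times $t^k$, and $d_\fp(X)\gg|t|^kd_\fq(\xi)$.
\item We have $d(te+\xi)\ll|t|^kd_\fq(\xi)$ as soon as $|t|$ is large in terms of $\xi$. The implied constant does not depend on $\xi$.
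\end{enumerate}
\end{lemma}

\begin{proof}
Use a basis adapted to $\fh=\fh(2)\oplus\fh(1)\oplus\fc\oplus\fq\oplus\fh(-1)\oplus\fh(-2)$. For the form $B_X$ on $\fp$, the space $\fh(2)$ pairs only with $\fc$, and $\fh(1)$ only with itself. Both pairings are given by $tB_e$, and they are perfect by~\eqref{bijections}. So if $I$ consists of the basis of $\fc\oplus\fn$ and a subset $I'$ of the basis of $\fq$, then $\Pf_I(B_X)=\pm t^k\Pf(B_e|_{\fc\oplus\fn})\Pf_{I'}(B_\xi)$. This proves (1).

On $\fh$, the form $B_e$ has rank $2k$ and radical $\fq\oplus\fh(-1)\oplus\fh(-2)$. Hence each $\Pf_I(tB_e+B_\xi)$ is a polynomial in $t$ of degree at most $k$. Its coefficient of $t^k$ is zero, or is $\pm\Pf(B_e|_{\fc\oplus\fn})$ times a Pfaffian of $B_\xi$ on part of this radical. On the radical, $\fh(-1)\oplus\fh(-2)$ lies in the kernel of $B_\xi$. So the coefficient is $\ll d_\fq(\xi)$, which proves (2).
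\end{proof}

\begin{lemma}\label{slice}
\leavevmode
\begin{enumerate}
\item The variety $\bW_e$ is smooth and symplectic, of codimension $2k$ in $\bW$. Its components that meet $W_e$ are Hamiltonian cones for $\mathbf{Q}$, with moment map $\Phi_e$.
\item Every component $\bW'$ of $\bW_e$ satisfies $\kappa_{R_Q}(\bW')=\kappa_{R_H}(\bW)$.
\item There is a constant $C_e>0$ such that $\vol(K_P\gamma_t\cE)=C_e|t|^k\vol(\cE)$ for all $t\in\varpi^{2\mathbb{Z}}$ and all $K_Q$-stable Borel sets $\cE\subseteq W_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\fq+\fn=(\fc\oplus\fn)^\perp$, so $\bW_e$ is a level set of the functions $\langle\Phi,Y\rangle$ with $Y\in\fc\oplus\fn$. By Lemma~\ref{pfaffian}(1), their matrix of Poisson brackets is invertible along $\bW_e$. Thus $\bW_e$ is smooth, and at each of its points there is an $\omega$-orthogonal decomposition
\begin{equation}\label{tangent}
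T_w\bW=(\fc\oplus\fn)w\oplus T_w\bW_e .
\end{equation}
Composing the action of $s\in\mathbf{G}_m$ with that of $\theta^\vee(s)$ gives an action on $\bW_e$ that commutes with $\mathbf{Q}$ and multiplies $\omega$ and $\Phi_e$ by $s^2$. This proves (1).

By~\eqref{rdecomp} and~\eqref{tangent}, the space $(\fr_Hw)^\omega$ is the orthogonal sum of a line and of the symplectic orthogonal of $\fr_Qw$ in $T_w\bW_e$. So $\omega$ has the same rank on $(\fr_Hw)^\omega$ as on that orthogonal. This rank equals $\kappa_{R_H}(\bW)$ on a dense open $\mathbf{P}_0$-stable subset of $\bW$. The subset meets every component of $\bW_e$, because $\mathbf{P}_0\times\bW_e\to\bW$ is smooth by~\eqref{tangent}. This proves (2).

An element of $P$ that carries a point of $e+\fq+\fn$ to another such point lies in $Q^+$. Indeed, its Levi component fixes $e$, and then its component in $N$ is trivial by the uniqueness noted above. Hence $P\times^{Q^+}W_e\to W$ is an open embedding. By~\eqref{tangent} and Lemma~\ref{pfaffian}(1), the Liouville measure of $W$ along $W_e$ is the product of that of $W_e$ and a constant volume element on $\fp/\fq$. Being $P$-invariant, it is everywhere the integral of the Liouville measures of the fibres against an invariant measure on $P/Q^+$.

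Now $\gamma_t^{-1}K_P\gamma_t$ meets $Q^+$ in $K_Q$, and its Haar measure in $P$ is $|t|^k$ times that of $K_P$. Since $\vol(K_P\gamma_t\cE)=\vol(\gamma_t^{-1}K_P\gamma_t\cE)$, part (3) follows.
\end{proof}

\begin{lemma}\label{cover}
There are finitely many triples $(g,e,\mathcal{C})$, with $g\in H_1$, $e\in\fh(-2)$ nonzero and $\mathcal{C}\subset(\fq\cap\fh_1)+\fn$ compact, such that every nonzero element of $\fh_1$ lies in one of the sets
\[
g\,(K_P\cap H_1)\cdot t(e+\mathcal{C}),\qquad t\in\varpi^{2\mathbb{Z}}.
\]
In particular, $W_e$ is nonempty for some $e$.
\end{lemma}

\begin{proof}
The $H_1$-conjugates of $\fh(2)$ span the simple ideal $\fh_1$. So a nonzero element of $\fh_1$ has a conjugate with a nonzero component $e$ in $\fh(-2)$, and hence a conjugate $e+y$ with $y\in(\fq\cap\fh_1)+\fn$. If $\mathcal{C}$ is a compact open neighbourhood of $y$ in that space, then $(K_P\cap H_1)(e+\mathcal{C})$ is open in $\fh_1$, by~\eqref{bijections}. The claim follows because $(\fh_1\smallsetminus\{0\})/\varpi^{2\mathbb{Z}}$ is compact.
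\end{proof}

\subsection{Comparison of volumes}

\begin{proposition}\label{key}
The cone $W$ is moderate if and only if the measure $\nu_e=(\Phi_e)_*\vol$ on $\fq$ is moderate for every nonzero $e\in\fh(-2)$.
\end{proposition}

\begin{proof}
Suppose that $W$ is moderate. Let $\xi\in\fq$, and let $\cE$ be a compact $K_Q$-stable subset of $W_e$ with $\Phi_e(\cE)\subseteq K_Q(\xi+\Lambda\cap\fq)$. The element $\gamma_t$ fixes $\fq$, and it contracts $\fn$ as $|t|\to\infty$. So for large $|t|$ we have $\Phi(K_P\gamma_t\cE)\subseteq K(te+\xi+\Lambda)$. By Lemma~\ref{slice}(3), \eqref{second} and Lemma~\ref{pfaffian}(2),
\[
|t|^k\vol(\cE)\ll d(te+\xi)\ll|t|^kd_\fq(\xi).
\]
The constants do not depend on $\xi$ or $\cE$. Taking the supremum over $\cE$ shows that $\nu_e$ is moderate.

Conversely, suppose that each $\nu_e$ is moderate. We shall use only the finitely many $e$ of Lemma~\ref{cover}. For a fixed lattice $\Lambda_\fq\subset\fq$, Lemma~\ref{slice}(3) and~\eqref{second} give
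\begin{equation}\label{shell}
\nu_W\bigl(K_P(te+\xi+\Lambda_\fq+\fn)\bigr)\ll|t|^kd_\fq(\xi)\qquad(t\in\varpi^{2\mathbb{Z}},\ \xi\in\fq).
\end{equation}
We bound $d(X)\nu_W(X+\Lambda)$ in two cases.

\emph{Case 1: $|X^1|$ is large.} By Lemma~\ref{cover}, we may assume that $X=te+\xi+y$ with $|t|$ large, $y\in\fn$, $\xi\in\fq$ and $|\xi^1|\ll|t|$, provided that we replace $\Lambda$ by a fixed larger lattice $\Lambda'$. By~\eqref{bijections}, the map
\[
(\fc\oplus\fn)\times(\fq\cap\fh_1)\longrightarrow\fh_1/\fn,\qquad(Y,\eta)\longmapsto\exp(Y)\cdot(e+\eta),
\]
defined for small $Y$, has invertible differential at each point $(0,\eta)$. The inverse function theorem applies uniformly for $\eta$ in a compact set. So for small $\epsilon$, a point within $\epsilon$ of $e+\eta$ is the image of a point within $O(\epsilon)$ of $(0,\eta)$. Taking $\eta=t^{-1}\xi^1$ and $\epsilon\asymp|t|^{-1}$, we obtain a fixed lattice $\Lambda_\fq$ such that
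\[
X+\Lambda'+\fn\subseteq K_P(te+\xi+\Lambda_\fq+\fn).
\]
Now Lemma~\ref{integrality}, \eqref{shell} and Lemma~\ref{pfaffian}(1) give
\[
d(X)\,\nu_W(X+\Lambda')\ll\frac{|t|^kd_\fq(\xi)}{d_\fp(X)}\ll1 .
\]

\emph{Case 2: $|X^1|$ is bounded.} Here $d(X)\asymp d_\fq(X')$, because $\fh'\subseteq\fq$. Let $J=(K\cap H_1)(K\cap H')$, and note that $K\cap H'\subseteq K_P$. The elements of $J(X+\Lambda)$ have bounded $\fh_1$-component, and their $\fh'$-component is within bounded distance of $(K\cap H')X'$.

Those with zero $\fh_1$-component form a null set for $\nu_W$, since $\Phi^1\not\equiv0$. By Lemma~\ref{cover}, each of the others lies in a set $gK_P(te+X'+\Lambda_\fq+\fn)$ with $|t|\ll1$, for a fixed lattice $\Lambda_\fq$. As $k>0$, summing~\eqref{shell} over $t$ gives
\[
\nu_W\bigl(J(X+\Lambda)\bigr)\ll d(X)\sum_{|t|\ll1}|t|^k\ll d(X).
\]
The left side is $\asymp d(X)^2\nu_W(X+\Lambda)$, and the proof is complete.
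\end{proof}

\section{The criterion for bounded multiplicities}\label{criterion}

\subsection{The last step of the reduction}

\begin{lemma}\label{necessary}
If $W$ is moderate, then $\kappa_H(\bW)=0$.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be as in~\eqref{defect}. Choose a small compact open set $\cE\subset W$ on which $d\Phi$ has rank $a$ and $B_{\Phi(w)}$ has rank $b$. Then $\Phi(\cE)$ lies in a compact submanifold of dimension $a$.

For large $|s|$, the set $s\cE$ has volume $\asymp|s|^{\dim\bW}$, and its image $s^2\Phi(\cE)$ meets $\ll|s|^{2a}$ cosets of $\Lambda$. On this image $d\gg|s|^b$. So one of these cosets satisfies $d(X)\nu_W(X+\Lambda)\gg|s|^{\dim\bW-2a+b}$. The exponent is $\kappa_H(\bW)$, which must therefore vanish.
\end{proof}

\begin{lemma}\label{compact}
If $\mathbf{H}$ is anisotropic and $\kappa_H(\bW)=0$, then $W$ is moderate.
\end{lemma}

\begin{proof}
Removing a null set, we may assume that $d\Phi$ and $B_{\Phi(w)}$ have constant rank on $\bW$. Then every $\fh w$ is coisotropic. The group $H$ is compact, all elements of $\fh$ are semisimple, and their centralizers fall into finitely many $H$-conjugacy classes. Fix such a centralizer $\mathbf{L}$, with connected centre $\mathbf{T}$. Let $W_L$ be the set of $w\in W$ such that $\Phi(w)$ has centralizer $\mathbf{L}$, so that $\Phi(W_L)\subseteq\ft$. For $X\in\fh$ put
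\[
\cE=\{w\in W_L\mid\Phi(w)\in H(X+\Lambda)\}.
\]
By~\eqref{second}, it suffices to prove that $\vol(H\cE)\ll d(X)$.

At $w\in W_L$, the map $\Phi$ is transversal to $\fl$, because $[\fh,\Phi(w)]=\fl^\perp$. The centralizer of an element of $\fl$ near $\Phi(w)$ is contained in $\fl$. So the constancy of rank shows that $W_L$ is open in the manifold $\Phi^{-1}(\fl)$. By~\eqref{moment} we have an orthogonal sum of symplectic spaces $T_wW=\fl^\perp w\oplus T_wW_L$. Writing $\vol_L$ for the Liouville measure of $W_L$, and using that $H/L$ is compact, we get
\[
\vol(H\cE)\ll\int_\cE\bigl|\Pf(B_{\Phi(w)}|_{\fl^\perp})\bigr|\,d\vol_L(w)\ll d(X)\vol_L(\cE).
\]
It remains to show that $\vol_L(\cE)\ll1$. We bound the image and the fibres of $\Phi$ on $\cE$ separately.

Diagonalize $\ft$ in a faithful representation over a finite extension of $F$. If $\eta,\eta_0\in\Phi(\cE)$, then an $H$-conjugate of $\eta$ is within bounded distance of the diagonal matrix $\eta_0$. So each eigenvalue of $\eta$ is within bounded distance of an eigenvalue of $\eta_0$. Therefore $\Phi(\cE)$ lies in a bounded number of balls of bounded radius in $\ft$.

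The moment map for $[\fl,\fl]$ vanishes on $W_L$, so $\fl w=\ft w$. This space is isotropic and coisotropic in $T_wW_L$, so it is Lagrangian, and $\ker d\Phi_w=\ft w$. In particular $\dim\ft_w$ is constant. A torus acting on a variety has only finitely many stabilizers. Hence $W_L$ is a finite union of open pieces, on each of which $\ft_w$ is a fixed subspace $\ft_0$. By~\eqref{moment}, the map $\Phi$ is a submersion from such a piece to $\ft\cap\ft_0^\perp=(\ft/\ft_0)^*$. The measure $\vol_L$ is the product of a Haar measure on this space and the measure on the fibres defined by a fixed volume element of $\ft/\ft_0$.

Since $\ker d\Phi_w=\ft w$, the orbit $\mathbf{T}w$ is open in the variety $\Phi^{-1}(\Phi(w))$. The fibres of a morphism have a bounded number of irreducible components, so each fibre in $W_L$ is covered by a bounded number of such orbits. The $F$-points of $\mathbf{T}w$ form a copy of $(\mathbf{T}/\mathbf{T}_w)(F)$, which is one of finitely many compact groups. So the fibres have bounded volume, and $\vol_L(\cE)\ll1$.
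\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{cones}
A Hamiltonian cone $W$ for $\mathbf{H}$ is moderate if and only if $\kappa_R(\bW)=0$.
\end{theorem}

\begin{proof}
We use induction on $\dim\mathbf{H}$. Suppose that $\Phi$ has a nonzero component in some isotropic simple ideal. Then the claim follows from Proposition~\ref{key}, Lemmas~\ref{slice} and~\ref{cover}, and the induction hypothesis for the groups $\mathbf{Q}$.

Otherwise, the isotropic simple factors act trivially. Write $\fh=\fh_{\mathrm{an}}\oplus\mathfrak{z}\oplus\fh_{\mathrm{is}}$, where the summands are the Lie algebras of the largest connected anisotropic normal subgroup, of the split centre, and of the product of the isotropic simple factors. Then $\fr w=\fh_{\mathrm{an}}w$ for all $w$.

If $\kappa_R(\bW)=0$, then $W$ is moderate for $\mathbf{H}_{\mathrm{an}}$, by Lemma~\ref{compact}. On $\Phi(W)$ we have $d\asymp d_{\fh_{\mathrm{an}}}$, so $W$ is moderate for $\mathbf{H}$ as well.

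Conversely, let $W$ be moderate, and let $\lambda$ be a cocharacter of the split centre. The element $\lambda(\varpi)$ preserves the Liouville measure and each of the open sets $\Phi^{-1}(X+\Lambda)$, which have finite volume. By Poincar\'e recurrence, almost every $w$ is a limit of points $\lambda(\varpi)^{j}w$ with $j\to\infty$. For an algebraic action, the map from $F^\times/\mathrm{Stab}(w)$ onto the orbit of $w$ is a homeomorphism. So the stabilizer of such a $w$ is infinite, and $\lambda$ fixes $w$. Hence the split centre acts trivially, and $\fr w=\fh w$. Lemma~\ref{necessary} now gives $\kappa_R(\bW)=0$.
\end{proof}

\begin{theorem}\label{main}
A representation $\pi$ of $G$ of finite length has bounded multiplicities if and only if $\kappa_R(\mathbf{O})=0$ for every $\cO$ with $c_\cO(\pi)\neq0$. This holds if and only if $F[\WF(\pi)]^{\mathbf{R}}$ is Poisson commutative.
\end{theorem}

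\begin{proof}
The restriction maps from $F[\WF(\pi)]^{\mathbf{R}}$ to the algebras $F[\overline{\mathbf{O}}]^{\mathbf{R}}$, for the orbits $\cO$ that occur, are surjective and jointly injective. So the last two conditions are equivalent, by Lemma~\ref{closure}. If they hold, then $\nu_\pi$ is moderate by Theorem~\ref{cones}, and $\pi$ has bounded multiplicities by Lemma~\ref{formula}.

Conversely, suppose that $\nu_\pi$ is moderate. Let $\nu^{(\delta)}$ be the sum of the terms of $\nu_\pi$ with $\dim\cO=\delta$. For each fixed $j\geq0$, the expression
\[
d(X)\,\nu_\pi\bigl(\varpi^{-2j}(X+\Lambda)\bigr)=\sum_\delta q^{j\delta}\,d(X)\,\nu^{(\delta)}(X+\Lambda)
\]
is bounded in $X$. Inverting a Vandermonde matrix, we see that each $\nu^{(\delta)}$ is moderate.

Call $\cO$ \emph{bad} if it occurs and $\kappa_R(\mathbf{O})\ne0$. Suppose that there is a bad orbit, and let $\cO$ be one of the largest dimension $\delta$. By Lemma~\ref{closure}, it is not in the closure of any other orbit that occurs. So for $X\in\cO$ and large $j$, the coset $\varpi^{-2j}X+\Lambda$ meets no other such orbit. Multiplicities are nonnegative, so Lemma~\ref{formula} shows that $c_\cO(\pi)>0$.

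Now remove from $\nu^{(\delta)}$ the terms that are not bad, which are moderate. What remains is a moderate combination of the measures of bad orbits, with positive coefficients. Each of these measures is then moderate, contradicting Theorem~\ref{cones}.
\end{proof}

\section{Multiplicity one in Witt index one}\label{wittone}

Let $E$ be $F$ or a quadratic extension of $F$, with conjugation $x\mapsto\overline{x}$. Let $V$ be a nondegenerate hermitian space over $E$ of dimension $n$ and Witt index one. If $E\ne F$ we put $G=\mathrm{U}(V)$. If $E=F$ we assume $n\geq3$ and put $G=\mathrm{SO}(V)$.

The building of $G$ is a locally finite tree whose vertices have valence at least three, and whose ends are the isotropic lines of $V$. A maximal compact subgroup $\K$ is the stabilizer of a point $x$, which is a vertex or the midpoint of an edge inverted by $\K$.

Let $G^\dagger$ be the set of conjugate-linear maps $s$ of $V$ with $(su,sv)=\overline{(u,v)}$. When $E=F$ we also require $\det s=(-1)^{\lfloor n/2\rfloor}$. Any two elements of $G^\dagger$ differ by an element of $G$, and they act on the tree. We apply Gelfand's method, using an involution attached to a cyclic vector of the kind familiar from the multiplicity one theorems of~\cite{AGRS}. The point is that the vector can be chosen so that the involution fixes $x$.

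\begin{lemma}\label{reverser}
If $g\in G$ has distinct eigenvalues on $V$, then there is an involution $s\in G^\dagger$ with $sgs^{-1}=g^{-1}$ and $sx=x$.
\end{lemma}

\begin{proof}
Let $v$ be a cyclic vector for $g$. Since $(g^{-i}v,g^{-j}v)=\overline{(g^iv,g^jv)}$, the formula
\[
s_v\Bigl(\sum c_ig^iv\Bigr)=\sum\overline{c_i}\,g^{-i}v
\]
defines a conjugate-linear involution that conjugates the form. It fixes $v$, and it inverts the maximal torus $T\subset E[g]^\times$ that contains $g$. If $E=F$, it acts on $V\cong F[g]$ by $g\mapsto g^{-1}$. This permutes the eigenvalues by $\lfloor n/2\rfloor$ transpositions, because they are distinct and $\det g=1$. So $s_v\in G^\dagger$ in all cases.

The non-cyclic vectors lie in finitely many proper subspaces, and the isotropic vectors form a geometrically irreducible quadric over $F$. Hence the ends spanned by cyclic vectors are dense among all ends.

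Suppose that $T$ is compact. It lies in no proper parabolic subgroup, so it fixes no end. Its set of fixed points is therefore nonempty and bounded, and the circumcentre $o$ of this set is fixed by every $s_v$. The ends whose ray from $o$ contains $x$ form a nonempty open set. Choose a cyclic $v$ spanning one of them. Then $s_v$ fixes this ray, and hence $x$.

Suppose that $T$ is not compact. Its split part determines an apartment $\ell$, whose two ends are eigenlines of $g$. Each $s_v$ preserves $\ell$ and exchanges its ends. If $x\notin\ell$, or if $x$ is a vertex, then the ends off $\ell$ whose ray from $\ell$ contains $x$ form a nonempty open set. We conclude as before.

There remains the case in which $x$ is the midpoint of an edge of $\ell$. Then $G$ exchanges the two classes of vertices. The group $G$ is generated by unipotent elements, which preserve the classes, and by the Levi subgroup $M\supseteq T$. So $M$ contains a translation of $\ell$ of odd length. It also contains those of even length. Since $M$ is the product of a compact group and a central subgroup $E^\times\subseteq T$, the torus $T$ contains the translations of length one. Choose $s_v$ fixing an endpoint of the edge, and $u\in T$ translating that endpoint to the other. Then $s=us_v$ has the required properties.
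\end{proof}

\begin{theorem}\label{multone}
Every irreducible representation $\pi$ of $G$ is multiplicity free on $\K$.
\end{theorem}

\begin{proof}
Fix an involution $c\in G^\dagger$ with $cx=x$. Then $\iota(g)=cg^{-1}c^{-1}$ is an anti-involution of $G$. If $g$ and $s$ are as in Lemma~\ref{reverser}, then $cs\in\K$ conjugates $g$ to $\iota(g)$. Such $g$ are dense. So $\iota$ fixes every function in $C_c^\infty(G)$ that is invariant under conjugation by $\K$, and these functions form a commutative convolution algebra.

The $\tau$-isotypic subspace of $\pi$ is finite-dimensional. Since $\pi$ is irreducible, each endomorphism of this subspace comes from a function in $C_c^\infty(G)$. Averaging over $\K$, we see that each $\K$-endomorphism comes from the commutative algebra above. Hence $m(\pi,\tau)\le1$.
\end{proof}

\begin{remark}\label{spin}
The same argument applies to $\mathrm{GSpin}(V)$ and the preimage of $\K$ in it, which is compact modulo the centre. Take $\iota(g)=c(g^*)$, where $*$ is the reversal of the Clifford algebra and $\mathrm{O}(V)$ acts on that algebra by functoriality. If $s$ is attached to the image of $g$ in $\mathrm{SO}(V)$, then $s(g^*)$ is a scalar multiple of $g$. The two elements have the same trace in the Clifford algebra, so they are equal on the dense set where this trace is nonzero. Finally, $cs\in\mathrm{SO}(V)$ lifts to $\mathrm{GSpin}(V)$, and it acts as conjugation by any lift.
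\end{remark}

\section{Applications}\label{applications}

\subsection{Split groups}

\begin{corollary}\label{split}
Let $\mathbf{G}$ be split. A representation $\pi$ of finite length has bounded multiplicities if and only if $(\ad X)^4=0$ for all $X\in\WF(\pi)$.
\end{corollary}

\begin{proof}
We claim that, for split $\mathbf{H}$, we have $\kappa_R(\bW)=0$ exactly when the Borel subgroup $\mathbf{P}_0$ has an open orbit on $\bW$. The groups $\mathbf{Q}$ are again split. By~\eqref{rdecomp}, \eqref{tangent} and Lemma~\ref{slice}(2), neither condition changes when $\bW$ is replaced by a component of $\bW_e$. So we may assume that the derived group acts trivially. Then $\fr w=0$ and $\fp_0w$ is isotropic, and both conditions say that $\dim\bW=0$.

By Panyushev's theorem~\cite{Pan}, a Borel subgroup has an open orbit on the orbit of a nilpotent element $X$ if and only if $(\ad X)^4=0$. Now apply Theorem~\ref{main}.
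\end{proof}

For $\mathrm{GL}(n)$ and $\mathrm{Sp}(2n)$ the condition reads $X^2=0$.

\subsection{Unitary groups}

\begin{corollary}\label{unitary}
Let $G$ be the unitary group of a hermitian space of dimension $n$ and Witt index $r\geq2$ over a quadratic extension of $F$, and let $\pi$ have finite length. If $(n,r)\ne(6,2)$, then $\pi$ has bounded multiplicities if and only if $\rk(X^2)\le1$ on $\WF(\pi)$. If $(n,r)=(6,2)$, the condition is that $X^3=0$ on $\WF(\pi)$.
\end{corollary}

\begin{proof}
Let $X\in\fg$ be nilpotent of rank $\rho>0$, with orbit $\mathbf{O}$. We must decide when $\kappa_R(\mathbf{O})=0$. Let $\mathbf{O}'\subset\mathfrak{gl}_\rho$ be the orbit of the restriction of $X$ to its image. The elements of $\mathbf{O}'$ have the same rank as $X^2$, and $\dim\mathbf{O}=\dim\mathbf{O}'+2\rho(n-\rho)$.

Put $j=\min(\rho,r)$ and $m=n-2j$. One step of the reduction removes a hyperbolic plane and adds a factor $\mathrm{U}(1)$. We can perform $j$ steps, since the lower left minors of size at most $\rho$ are generically nonzero on $\mathbf{O}$. Over $\overline{F}$, in a suitable basis, the resulting variety $\bW'$ consists of the elements of $\mathbf{O}$ of the form
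\[
\begin{pmatrix}A&*&*\\0&y&*\\1&0&D\end{pmatrix}.
\]
Here the blocks have sizes $j,m,j$, the matrix $A$ is upper triangular, $D$ is lower triangular, and $A$ and $D$ have the same diagonal $z$. The acting group is a form of $\mathrm{GL}_1^j\times\mathrm{GL}_m$, with moment map $(z,y)$, and
\[
\rk y\le\rho-j,\qquad2\textstyle\sum z_i+\operatorname{tr}y=0,\qquad\dim\bW'=\dim\mathbf{O}-2j(n-j).
\]
Either $y=0$ throughout, or the group is anisotropic. So Lemma~\ref{slice}(2) and~\eqref{defect} give $\kappa_R(\mathbf{O})=\dim\bW'-2a+b$, where $a$ and $b$ may be computed on any component of $\bW'$.

When $\rho-j\le m$, we obtain points of $\bW'$ as follows. Take $Y\in\mathbf{O}'$ whose last $\rho-j$ rows are independent, and write
\[
Y=\begin{pmatrix}A+D&Y_{12}\\Y_{21}&y\end{pmatrix},\qquad
u=\begin{pmatrix}A&Y_{12}\\0&1\\1&0\end{pmatrix},\qquad
v=\begin{pmatrix}1&0&D\\0&y&Y_{21}\end{pmatrix},
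\]
with $A$ and $D$ as above. Pad the middle blocks of $u$ and $v$ with zeros to size $m$. Then $u$ is injective, $v$ is surjective and $vu=Y$. So $uv$ is a point of $\bW'$. Its moment consists of the lower right block $y$ of $Y$, padded with zeros, and $z_i=Y_{ii}/2$ for $i\le j$.

\emph{Suppose that $\rho\le r+1$.} Put $\epsilon=0$ if $\rho=j$, and $\epsilon=2(m-1)$ if $\rho=j+1$. Then $\dim\bW'=\dim\mathbf{O}'+\epsilon$. If $\rho=j$ or $m=0$, then $a\le j-1$ and $b=0$. Otherwise $y$ has rank at most one and $z$ determines its trace, so $a-b\le j$ and $b\le2(m-1)$. In every case $2a-b\le2(\rho-1)+\epsilon$, and hence
\[
\kappa_R(\mathbf{O})\geq\dim\mathbf{O}'-2(\rho-1).
\]
The right side is positive if $\rk(X^2)\geq2$. If $\rk(X^2)=1$, it is zero, and $n\geq2\rho-1$ gives $\rho-j\le m$. The diagonal of a nilpotent matrix of rank one is subject only to having sum zero. So the points constructed above show that the bounds on $a$ and $b$ are attained, and $\kappa_R(\mathbf{O})=0$. If $X^2=0$, then $\rho\le r$ and $\dim\bW'=0$, so again $\kappa_R(\mathbf{O})=0$.

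\emph{Suppose that $\rho\geq r+2$.} The space $\ker X\cap\operatorname{im}X$ is totally isotropic, so $\rk(X^2)\geq2$. If $X^3\neq0$, then $\overline{\mathbf{O}}$ contains the orbit $(4,1^{n-4})$, of rank three. Otherwise it contains $(3,3,1^{n-6})$, of rank four. Both orbits have $F$-points, as $r\geq2$. By the previous case and Lemma~\ref{closure}, we get $\kappa_R(\mathbf{O})>0$ unless $X^3=0$ and $r=2$. Since $n\le2r+2$, this leaves only $n=6$ and the partition $(3,3)$.

For that orbit, $j=m=2$ and $\dim\bW'=8$, and $\mathbf{O}'$ has partition $(2,2)$. Take $Y$ to be the conjugate of $\begin{psmallmatrix}-y&-y^2\\1&y\end{psmallmatrix}$ by $\mathrm{diag}(g,1)$, with $y\in\mathfrak{gl}_2$ and $g\in\mathrm{GL}_2$ arbitrary. This gives $a=5$ and $b=2$, so $\kappa_R(\mathbf{O})=0$.
\end{proof}

\subsection{Groups of rank one}
Table~\ref{table} lists, up to isogeny, the absolutely simple groups of relative rank one over a $p$-adic field~\cite[\S4]{Tit}. We write $\alpha$ for the simple relative root, and $D_\delta$ for a central division algebra of degree $\delta$.

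\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Group (all forms have Witt index one)&$\dim\fg_\alpha$&$\dim\fg_{2\alpha}$&absolute rank\\
\hline
$\mathrm{SL}_2(D_\delta)$&$\delta^2$&$0$&$2\delta-1$\\
$\mathrm{Spin}_5$&$3$&$0$&$2$\\
$\mathrm{SU}_3$&$2$&$1$&$2$\\
$\mathrm{SU}_4$&$4$&$1$&$3$\\
$\mathrm{SU}_3(D_2)$, hermitian&$4$&$3$&$3$\\
$\mathrm{SU}_4(D_2)$, skew-hermitian&$8$&$1$&$4$\\
$\mathrm{SU}_5(D_2)$, skew-hermitian&$12$&$1$&$5$\\
\hline
\end{tabular}
\vspace{1em}
\caption{Groups of relative rank one. For $\delta=1,2$ the first row is $\mathrm{Spin}_3$, $\mathrm{Spin}_6$.}
\label{table}
\end{table}

\begin{theorem}\label{rankone}
If every $F$-simple factor of $\mathbf{G}$ has $F$-rank at most one, then every irreducible representation of $G$ has bounded multiplicities. Otherwise some irreducible constituent of $C^\infty(G/P_0)$ has unbounded multiplicities, and so does every generic irreducible representation if $\mathbf{G}$ is quasi-split.
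\end{theorem}

\begin{proof}
The moment map of $\bW=T^*(\mathbf{G}/\mathbf{P}_0)$ is generically finite onto the closure of the Richardson orbit $\mathbf{O}_0$ of $\mathbf{P}_0$. So $\kappa_R(\bW)=\kappa_R(\mathbf{O}_0)$. Over the open Bruhat cell, $\bW$ is $T^*\mathbf{N}_0$, and the $\mathbf{R}$-invariant functions there form the Poisson algebra $\mathcal{A}=F[\fn_0^*]^{\mathbf{M}^1}$. By Lemma~\ref{separate}, applied to $\mathbf{M}^1$, we have $\kappa_R(\bW)=0$ if and only if $\mathcal{A}$ is commutative.

Suppose that some factor has rank at least two, and choose simple relative roots $\alpha,\beta$ with $\langle\beta,\alpha^\vee\rangle<0$. Nonzero $F$-points of $\fg_\alpha^*$ and $\fg_\beta^*$ have closed $\mathbf{M}^1$-orbits, so these spaces carry nonconstant invariants $\varphi_\alpha$ and $\varphi_\beta$. We have $\{\varphi_\alpha,\varphi_\beta\}(\xi)=\xi([d\varphi_\alpha(\xi),d\varphi_\beta(\xi)])$. The differentials do not depend on the component of $\xi$ in $\fg_{\alpha+\beta}^*$, and they are nonzero at a suitable $F$-point. Nonzero elements $u\in\fg_\alpha$ and $v\in\fg_\beta$ never commute, because $v$ has negative weight for an $\mathfrak{sl}_2$-triple through $u$. So $\mathcal{A}$ is not commutative.

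By Theorem~\ref{cones} and Lemma~\ref{cotangent}, the finite length representation $C^\infty(G/P_0)$ then has unbounded multiplicities. If $\mathbf{G}$ is quasi-split, $\mathbf{O}_0$ is the regular orbit. A regular orbit occurs in the expansion of each generic representation~\cite{MW,Var}, and Theorem~\ref{main} applies.

Now suppose that all factors have rank at most one. Each nilpotent element of $\fg$ is conjugate into $\fn_0$, so it lies in $\overline{\mathbf{O}_0}$. By Lemma~\ref{closure} and Theorem~\ref{main}, it suffices to prove that $\mathcal{A}$ is commutative. Each simple ideal of $\fg$ is absolutely simple over a finite extension of $F$. Over $\overline{F}$, the algebra $\mathcal{A}$ is contained in a tensor product of the corresponding algebras for these absolutely simple groups. So we may assume that $\mathbf{G}$ is in Table~\ref{table}.

If $\fg_{2\alpha}=0$, then $\fn_0$ is abelian and we are done. Otherwise, we claim that the kernel of $\mathbf{M}^1$ on $\fg_{2\alpha}$ has generic orbits of codimension at most one in $\fg_\alpha^*$. If $\dim\fg_{2\alpha}=1$, this kernel is $\mathbf{M}^1$. It has codimension one in $\mathbf{M}$, which has an open orbit on $\fg_{-\alpha}$ by $\mathfrak{sl}_2$-theory. For $\mathrm{SU}_3(D_2)$, the kernel contains $\mathrm{SL}_1(D_2)$, acting on $\fg_\alpha=D_2$ by multiplication. This proves the claim.

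It follows that, at a generic point, the $\fg_\alpha$-components of the differentials of any two elements of $\mathcal{A}$ are proportional. As $\fg_{2\alpha}$ is central in $\fn_0$, their Poisson bracket vanishes.
\end{proof}

\subsection{Uniform bounds}

\begin{theorem}\label{uniform}
The multiplicities $m(\pi,\tau)$ are bounded independently of the irreducible representations $\pi$ and $\tau$ if and only if every isotropic simple ideal of $\fg$ is $\mathfrak{su}(V)$ or $\mathfrak{so}(V)$, for a space $V$ of Witt index one over a finite extension of $F$.
\end{theorem}

\begin{proof}
Tori and compact groups have a uniform bound, and the property passes to finite products and to quotients. By Clifford theory and \S\ref{reptheory}, it is unchanged on passing to or from an open normal subgroup of finite index. It also passes from $G$ to the $F$-points of the derived group. Indeed, their product with the centre has finite index in $G$, and irreducible representations extend to this product.

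So Theorem~\ref{multone} and Remark~\ref{spin} give uniform bounds for $\mathrm{SU}(V)$ and $\mathrm{Spin}(V)$. If $\fg$ is as in the statement, then a product of such groups, a compact group and a torus maps onto an open normal subgroup of finite index in $G$. This proves sufficiency.

Conversely, suppose that $G$ has a uniform bound. Then so does each simple factor of its adjoint group. Replacing $F$ by a finite extension, we may assume that $\mathbf{G}$ is adjoint, absolutely simple and isotropic. By Theorem~\ref{rankone} it has rank one.

The group $\mathbf{G}\times\mathbf{M}/\mathbf{A}$ acts transitively on $\mathbf{Y}=\mathbf{G}/\mathbf{A}\mathbf{N}_0$, and $\mathbf{Y}(F)=G/AN_0$ is compact. We have
\[
C^\infty(\mathbf{Y}(F))\cong\bigoplus_\sigma\bigl(\Ind_{P_0}^G\sigma\bigr)\boxtimes\sigma^\vee,
\]
where $\sigma$ runs over the irreducible representations of the compact group $M/A$. Each induced representation has length at most two~\cite[Theorem~2.8]{BZ}. So $C^\infty(\mathbf{Y}(F))$ has bounded multiplicities, and $\kappa_R(T^*\mathbf{Y})=0$ by Lemma~\ref{cotangent} and Theorem~\ref{cones}.

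Apply the reduction once, and write $\mathbf{Q}\times\mathbf{M}/\mathbf{A}$ for the resulting anisotropic group, with $\mathbf{Q}\subset\mathbf{G}$. It acts coisotropically on a variety of dimension
\[
2\dim\mathbf{Y}-2k=\dim\fg(1)+2\dim\mathbf{M}-2 .
\]
By~\eqref{defect} this dimension is $a+(a-b)$, which is at most the dimension of the group plus its absolute rank. Since $\dim\mathbf{Q}=\dim\mathbf{M}-\dim\fg(2)$, we obtain
\[
\dim\mathbf{N}_0\le\rk\mathbf{Q}+\rk\mathbf{G}\le2\rk\mathbf{G}-1,
\]
where the ranks are absolute. This excludes the last three rows of Table~\ref{table}. In the first row $\mathbf{Q}$ is isogenous to $\mathrm{SL}_1(D_\delta)$, so $\delta^2\le3\delta-2$ and $\delta\le2$. The remaining groups are those in the statement.
\end{proof}

\end{document}
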